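\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newcommand{\IF}{\mathbb F}
\newcommand{\IC}{\mathbb C}
\newcommand{\IM}{\mathbb M}
\newcommand{\e}{\varepsilon}
\newcommand{\Ra}{\Rightarrow}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Proj}{\mathcal P}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\title[Locally complete operator algebras]{Locally complete operator algebras\\ need not be complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1977 Behncke and Cuntz asked whether a $*$-subalgebra of a $C^*$-algebra is closed provided all its maximal commutative $*$-subalgebras are closed. We answer this question and its von Neumann algebra version in the negative. The free group factor $L(\IF_\infty)$ contains a proper norm dense $*$-subalgebra $B$ whose intersection with every hyperfinite von Neumann subalgebra is weakly closed. Intersecting $B$ with $C^*_r(\IF_\infty)$ gives a separable counterexample. The proof combines the Banakh--Bardyla closedness argument for semilattices, applied to projections in the rank metric, with a relative free entropy dimension.
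\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Kadison \cite{Kad} says that a $C^*$-algebra of operators is weakly closed if it contains the suprema of its bounded increasing nets. Pedersen \cite{Ped} showed that commuting operators suffice: a $C^*$-algebra of operators is weakly closed if so are its maximal commutative $*$-subalgebras. Both results assume that the algebra is complete in the norm. In this paper we ask whether completeness itself can be detected on commutative subalgebras.

The word ``weak'' will always refer to the ultraweak topology, and subalgebras of von Neumann algebras are assumed to contain the unit.

\begin{definition}
A $*$-subalgebra $B$
\begin{itemize}
\item of a $C^*$-algebra $A$ is called {\em $C^*$-local} if each maximal commutative $*$-subalgebra of $B$ is norm closed in $A$;
\item of a von Neumann algebra $M$ is called {\em $W^*$-local} if each maximal commutative $*$-subalgebra of $B$ is weakly closed in $M$.
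\end{itemize}
\end{definition}

By Zorn's Lemma, $B$ is $C^*$-local (resp. $W^*$-local) if and only if it contains the norm (resp. weak) closure of each of its commutative $*$-subalgebras. In particular, a $W^*$-local subalgebra contains all bounded Borel functions of its self-adjoint elements.

The first of the following problems is due to Behncke and Cuntz \cite{BC}. The second was posed by Thom \cite{Thom} in 2010.

\begin{problem}\label{p:BC}
Is each dense $C^*$-local subalgebra of a $C^*$-algebra $A$ equal to $A$?
\end{problem}

\begin{problem}\label{p:T}
Is each weakly dense $W^*$-local subalgebra of a von Neumann algebra $M$ equal to $M$?
\end{problem}

Behncke and Cuntz answered Problem~\ref{p:BC} affirmatively for the algebra of compact operators and for $AW^*$-algebras without a summand of type $\mathrm{II}_1$. As noted in \cite{Thom}, their work and Pedersen's give an affirmative answer to Problem~\ref{p:T} for algebras without such a summand. A related positive result was recently obtained by Blecher and Choi \cite{BCh}: normality of a weight can be tested on commutative subalgebras.

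We show that both problems have negative answers, and that the type $\mathrm{II}_1$ exception in the theorem of Behncke and Cuntz cannot be removed. Let $\IF_\infty$ be the free group with generators $u_1,u_2,\dots$, and let $C^*_r(\IF_\infty)\subset L(\IF_\infty)$ be its reduced $C^*$-algebra and its von Neumann algebra.

\begin{theorem}\label{t:main}
Each countable subset $S$ of $M=L(\IF_\infty)$ is contained in a $W^*$-local subalgebra $B\subset M$ such that
\begin{enumerate}
\item $B$ is norm dense in $M$ and $B\ne M$;
\item each maximal commutative $*$-subalgebra of $B$ is maximal commutative in $M$;
\item $B\cap Q$ is weakly closed for each hyperfinite von Neumann subalgebra $Q\subset M$;
\item $B\cap C^*_r(\IF_\infty)$ is a dense meager $C^*$-local subalgebra of $C^*_r(\IF_\infty)$.
\end{enumerate}
For $S=\{u_n\}_{n\ge1}$ the algebra $B$ can be chosen so that $\sum_{n\ge1}2^{-n}u_n\notin B$.
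\end{theorem}

Our starting point is a result on topological semilattices. A semilattice with a topology is called {\em $k$-complete} if each non-empty chain has an infimum and a supremum, and both lie in its closure. Banakh and Bardyla \cite{BB} proved that a $k$-complete subsemilattice of a Hausdorff topological semilattice is closed. Their idea is to recover a limit point as the supremum of a chain of infima of chains. Osipov and Kazachenko \cite{OK} have since extended this result to separately continuous operations.

Comparable projections commute, so a $W^*$-local algebra contains the infimum and the supremum of each chain of its projections. The meet of projections is not continuous in the norm or the strong topology, but in a finite algebra it is continuous in the rank metric. In Section~\ref{s:rank} we use the argument of \cite{BB} to show that a weakly dense $W^*$-local subalgebra is closed in this metric, and then that it is norm dense. Diagram 1 collects the implications for a weakly dense $*$-subalgebra $B$ of a von Neumann algebra $M$ with a faithful normal tracial state.
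{\small
$$
\xymatrix{
B=M\ar@{=>}[r]\ar@{=>}[d]&
\txt{$B\cap Q$ is weakly closed\\ for all hyperfinite $Q$}\ar@{=>}[r]&
\mbox{$W^*$-local}\ar@{=>}[r]\ar@{=>}[d]&
\txt{rank closed and\\ norm dense}\\
\mbox{norm closed}\ar@{=>}[rr]&&\mbox{$C^*$-local}
}
$$
}
\centerline{Diagram 1}
\smallskip

This suggests looking for a counterexample among the zero sets of functions which are continuous in rank but not in norm. In Sections~\ref{s:dim} and \ref{s:zero} we construct such a function. It is a relative form of Voiculescu's free entropy dimension \cite{V96}, expressed through covering numbers as in Jung \cite{J1}. Counting block diagonal matrices goes back to \cite{V96}, and the estimate for hyperfinite algebras follows the ideas of Jung \cite{J2,J3}; see \cite{Hayes} for later developments. Theorem~\ref{t:main} is proved in Section~\ref{s:free}.

The special case of Problem~\ref{p:T} for the hyperfinite $\mathrm{II}_1$ factor, also asked in \cite{Thom}, is not decided here.

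\section{Closedness of $W^*$-local subalgebras in the rank metric}\label{s:rank}

From now on $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and $\|x\|_2=\tau(x^*x)^{1/2}$. For $B\subset M$ we denote by $\Proj(B)$ the set of projections in $B$.

Let $l(x)$ be the range projection of $x\in M$ and let $\rk x=\tau(l(x))$. Then
$$\rk x^*=\rk x,\qquad \rk(x+y)\le\rk x+\rk y,\qquad \rk(xy)\le\min\{\rk x,\rk y\}.$$
Hence $\rho(x,y)=\rk(x-y)$ is a metric, called the {\em rank metric}, and the $\rho$-closure of a $*$-subalgebra is a $*$-subalgebra.

For projections $p,q$ we have $\tau(p\vee q)+\tau(p\wedge q)=\tau(p)+\tau(q)$, and the kernel projection of $p-q$ is $p\wedge q+(1-p\vee q)$. Therefore
$$\rho(p,q)=\tau(p\vee q)-\tau(p\wedge q)=2\tau(p\vee q)-\tau(p)-\tau(q).$$
We shall use two consequences of this formula:
\begin{gather}
\rho(p\wedge q,p'\wedge q')\le\rho(p,p')+\rho(q,q'),\label{eq:meet}\\
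\rho(l(x),l(y))\le2\rho(x,y).\label{eq:range}
\end{gather}
It suffices to check \eqref{eq:meet} for $q=q'$. Put $e=p\wedge p'$ and $f=p\vee p'$. Both $p\wedge q$ and $p'\wedge q$ lie between $e\wedge q$ and $f\wedge q$, and
$$\tau(f\wedge q)-\tau(e\wedge q)=\tau(f-e)-\tau(f\vee q-e\vee q)\le\rho(p,p').$$
Inequality \eqref{eq:range} follows from $l(x)\vee l(y)\le l(y)\vee l(x-y)$ and the symmetric relation. By \eqref{eq:meet}, $(\Proj(M),\wedge,\rho)$ is a topological semilattice.

\begin{theorem}\label{t:rank}
Each weakly dense $W^*$-local subalgebra $B\subset M$ is closed in the rank metric.
\end{theorem}

\begin{proof}
We begin with projections.

\begin{lemma}\label{l:proj}
The set $\Proj(B)$ is a $\rho$-closed subsemilattice of $\Proj(M)$, and contains the infimum and the supremum of each of its non-empty chains.
\end{lemma}

\begin{proof}
For $p,q\in\Proj(B)$ the meet $p\wedge q=1_{\{2\}}(p+q)$ belongs to $B$. A chain in $\Proj(B)$ generates a commutative $*$-subalgebra, so its infimum and supremum belong to $B$. They lie in the $\rho$-closure of the chain, because $\tau$ is normal and $\rho(p,q)=\tau(q-p)$ for $p\le q$. Thus $\Proj(B)$ is $k$-complete, and it is closed by \cite[Theorem 2.1]{BB}.

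In our metric setting the argument of \cite{BB} reads as follows. Let $p\in\Proj(M)$ and $p_n\in\Proj(B)$ satisfy $\rho(p_n,p)\le2^{-n}$. By \eqref{eq:meet}, the chain $\{p_n\wedge\dots\wedge p_m\}_{m\ge n}$ lies in the closed ball of radius $2^{1-n}$ around $p$. So does its infimum $q_n\in\Proj(B)$. The sequence $(q_n)$ increases, so it converges to $\sup_nq_n\in\Proj(B)$. Hence $p=\sup_nq_n\in B$.
\end{proof}

Let $\bar B$ be the $\rho$-closure of $B$ in $M$. We claim that
\begin{equation}\label{eq:off}
q\bar Bp\subset B\quad\mbox{for any orthogonal $p,q\in\Proj(B)$.}
\end{equation}
Take $y\in q\bar Bp$. Range projections of elements of $B$ belong to $B$, so $g:=l(p+y)\in B$ by \eqref{eq:range} and Lemma~\ref{l:proj}. If $c$ is the inverse of $p+y^*y$ in $pMp$, then $g=(p+y)c(p+y^*)$. Consequently $c=pgp$ and $yc=qgp$ belong to $B$. The inverse of $c$ in $pMp$ is a continuous function of $c$, so $y\in B$. This proves \eqref{eq:off}.

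Choose a maximal family $(v_i)$ of non-zero partial isometries in $B$ such that all the projections $v_i^*v_i$, $v_jv_j^*$ are pairwise orthogonal. The elements
$$p=\sum_iv_i^*v_i,\qquad q=\sum_iv_iv_i^*,\qquad \sigma=\sum_i(v_i+v_i^*)$$
are sums of commuting self-adjoint elements of $B$, so they belong to $B$. Moreover, $\sigma p\sigma=q$ and $\sigma q\sigma=p$. Put $r=1-p-q$.

Let $e\le r$ be a projection in $B$ and let $b\in(r-e)Be$ have polar decomposition $b=v|b|$. Then $v=(r-e)\operatorname{sign}(b+b^*)e\in B$, and the maximality of the family forces $v=0$. So $(r-e)Be=\{0\}$, which implies that $e$ commutes with $rBr$. By the spectral theorem, the projections of $rBr$ span a norm dense subspace of $rBr$. Hence $rBr$ is commutative, and its weak closure $rMr$ is contained in $B$.

Now take $x\in\bar B$ and decompose it with respect to $1=p+q+r$. The six off-diagonal corners belong to $B$ by \eqref{eq:off}. So do $pxp=\sigma\cdot q(\sigma x)p$ and $qxq=\sigma\cdot p(\sigma x)q$. Finally, $rxr\in rMr\subset B$. Thus $x\in B$.
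\end{proof}

A second use of the infima of tails improves weak density to norm density. The construction is of Egorov--Lusin type; compare \cite{Saito}.

\begin{theorem}\label{t:dense}
Each weakly dense $W^*$-local subalgebra $B\subset M$ is norm dense in $M$.
\end{theorem}

\begin{proof}
Fix $x\in M$ and $\e>0$. For $n\ge1$ choose $b_n\in B$ with $\|x-b_n\|_2\le4^{-n}\e$, and put
$$c_n=b_{n+1}-b_n,\qquad e_n=1_{[0,2^{-n}\e]}(|c_n|)\in B.$$
Then $\|c_ne_n\|\le2^{-n}\e$, and $\tau(1-e_n)\le4^{1-n}$ by Chebyshev's inequality. By Lemma~\ref{l:proj}, the projections $f_n=\bigwedge_{m\ge n}e_m$ belong to $B$. They increase, and $\tau(1-f_n)\le\sum_{m\ge n}4^{1-m}\to0$.

The series $\sum_{m\ge n}c_mf_n$ converges in norm, and it converges to $(x-b_n)f_n$ in $\|\cdot\|_2$. Hence $\|(x-b_n)f_n\|\le2^{1-n}\e$. Put $f_0=0$ and
$$y=\sum_{n\ge1}(x-b_n)(f_n-f_{n-1}),$$
so that $\|y\|\le2\e$. For every $m$ we have
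$$(x-y)f_m=\sum_{n=1}^mb_n(f_n-f_{n-1})\in B,$$
and these elements converge to $x-y$ in the rank metric. By Theorem~\ref{t:rank}, $x-y\in B$.
\end{proof}

\begin{corollary}\label{c:char}
For a weakly dense $W^*$-local subalgebra $B\subset M$ the following conditions are equivalent:
\begin{enumerate}
\item $B=M$;
\item $B$ is norm closed;
\item $B$ is $\rho$-dense in $M$;
\item $\Proj(B)$ is $\rho$-dense in $\Proj(M)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (1) implies the other conditions. Theorems~\ref{t:dense} and \ref{t:rank} give $(2)\Ra(1)$ and $(3)\Ra(1)$. If (4) holds, then $\Proj(B)=\Proj(M)$ by Lemma~\ref{l:proj}. Each self-adjoint element of $M$ lies in the closure of the commutative algebra spanned by its spectral projections, so $B=M$.
\end{proof}

\section{A relative dimension of finite sets}\label{s:dim}

Let $\IM_k$ be the algebra of complex $k\times k$ matrices, with the normalized trace $\tr$ and the corresponding norm $\|\cdot\|_2$. A {\em model} is an arbitrary map $\varphi:M\to\IM_k$ such that $\|\varphi(x)\|\le2\|x\|$ for all $x\in M$. A {\em test} is a finite set of conditions of the form
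$$\big|\tr\Theta(\varphi(x_1),\dots,\varphi(x_n))-\tau(\Theta(x_1,\dots,x_n))\big|<\eta,$$
where $\Theta$ is a non-commutative $*$-polynomial, $x_1,\dots,x_n\in M$ and $\eta>0$. By $\Gamma_k(T)$ we denote the set of models in $\IM_k$ that satisfy a test $T$. This set decreases as $T$ grows. Considering $\Theta^*\Theta$, we see that
\begin{itemize}
\item[$(*)$] if $\|\Theta(x_1,\dots,x_n)\|_2<\eta$, then $\|\Theta(\varphi(x_1),\dots,\varphi(x_n))\|_2<\eta$ for all models $\varphi$ satisfying a suitable test.
\end{itemize}

For a finite set $a\subset M$, a set $E$ of models in $\IM_k$ is called {\em $(a,\e)$-small} if $\|\varphi(x)-\psi(x)\|_2\le\e$ for all $\varphi,\psi\in E$ and $x\in a$.

\begin{definition}
For finite sets $a,b\subset M$ let $N_k(b|a;\e,T)$ be the least integer $N\ge1$ such that each $(a,\e)$-small subset of $\Gamma_k(T)$ is a union of at most $N$ sets which are $(b,\e)$-small. Put
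$$h_\e(b|a)=\inf_T\limsup_{k\to\infty}\frac{\log N_k(b|a;\e,T)}{k^2},\qquad
\delta(b|a)=\limsup_{\e\to0}\frac{h_\e(b|a)}{\log(1/\e)}.$$
\end{definition}

We write $x$ instead of $\{x\}$. Our upper estimates rest on the usual volume bound:
\begin{itemize}
\item[$(**)$] a ball of radius $R$ in a real normed space of dimension $n$ contains an $\e$-net of cardinality at most $(1+2R/\e)^n$.
\end{itemize}
Since $\IM_k$ has real dimension $2k^2$, we get $0\le\delta(b|a)\le2|b|$.

\begin{lemma}\label{l:chain}
The quantity $\delta(b|a)$ is increasing in $b$ and decreasing in $a$, and
$$\delta(b\cup c|a)\le\delta(b|a)+\delta(c|a\cup b).$$
The same holds for each $h_\e$.
\end{lemma}

\begin{proof}
Monotonicity is clear. Split an $(a,\e)$-small subset of $\Gamma_k(T)$ into at most $N_k(b|a;\e,T)$ subsets which are $(b,\e)$-small. These are $(a\cup b,\e)$-small, so each splits into at most $N_k(c|a\cup b;\e,T)$ subsets which are $(b\cup c,\e)$-small. Now take logarithms and pass to the limits, using that the union of two tests is a test.
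\end{proof}

A von Neumann subalgebra $Q\subset M$ is {\em hyperfinite} if each of its finite subsets can be approximated in $\|\cdot\|_2$, as closely as we wish, by elements of a finite-dimensional $*$-subalgebra of $Q$. The following fact is known (see \cite{J2}); we include a proof.

\begin{lemma}\label{l:conj}
Let $b$ be a finite subset of a hyperfinite subalgebra of $M$, and let $\e>0$. There is a test $T$ such that for any $k$ and $\varphi,\psi\in\Gamma_k(T)$ some unitary $U\in\IM_k$ satisfies $\|\varphi(x)-U\psi(x)U^*\|_2\le\e$ for all $x\in b$.
\end{lemma}

\begin{proof}
Choose a finite-dimensional unital $*$-subalgebra $D$ at $\|\cdot\|_2$-distance less than $\e/4$ from each $x\in b$. Let $c$ be the union of $b$ and a basis of $D$. Let $T_n$ prescribe all $*$-moments of $c$ of length at most $n$ with accuracy $1/n$.

Suppose that each $T_n$ fails, as witnessed by $\varphi_n,\psi_n\in\Gamma_{k_n}(T_n)$. The values of these models on $c$ define two trace-preserving unital $*$-homomorphisms from the $*$-algebra generated by $c$ to the tracial ultraproduct $\prod_\omega\IM_{k_n}$, where $\omega$ is a free ultrafilter. This ultraproduct is a finite factor, so the restrictions to $D$ are conjugate by a unitary. It lifts to a sequence of unitaries $U_n$. Then $\lim_\omega\|\varphi_n(x)-U_n\psi_n(x)U_n^*\|_2\le\e/2$ for all $x\in b$, a contradiction.
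\end{proof}

\begin{theorem}\label{t:upper}
Let $x\in M$, and let $p_1,\dots,p_n\in M$ be pairwise orthogonal projections with sum $z$.
\begin{enumerate}
\item If $x$ lies in the unital $*$-algebra generated by a finite set $a$, then $\delta(x|a)=0$.
\item If $x=f(y)$, where $y=y^*$ and $f:\mathbb R\to\mathbb R$ is Lipschitz, then $\delta(x|y)=0$.
\item $\delta(x|\emptyset)\le4\rk x$.
\item If $x=\sum_ip_ixp_i$, then $\delta(x|\{p_1,\dots,p_n\})\le2\sum_i\tau(p_i)^2$.
\item The inequality in \textup{(4)} also holds if $x=zxz$ and $x,p_1,\dots,p_n$ belong to one hyperfinite subalgebra.
\end{enumerate}
\end{theorem}

\begin{proof}
To prove that $\delta(x|a)\le\gamma$, it suffices to find $C\ge1$ with the following property. For each small enough $\e$ there is a test $T$ such that, for each $k$ and each non-empty $(a,\e)$-small set $E\subset\Gamma_k(T)$, the set $\{\varphi(x):\varphi\in E\}$ is covered by at most $(C/\e)^{\gamma k^2}$ balls of radius $C\e$ in $\|\cdot\|_2$. Indeed, by $(**)$ each such ball is covered by at most $(1+4C)^{2k^2}$ sets of diameter at most $\e$, and this factor does not affect $\delta$.

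In each case we fix such a set $E$ and a model $\psi\in E$, and let $\varphi$ run over $E$. We write $X\approx Y$ if $\|X-Y\|_2\le C\e$, where $C$ does not depend on $\e$, $k$ or the models. The test is chosen after $\e$, large enough for the finitely many uses of $(*)$ and Lemma~\ref{l:conj}.

For a projection $p\in M$ we may also assume that there is a projection $P\in\IM_k$ with
\begin{equation}\label{eq:P}
\|\varphi(p)-P\|_2\le\e\quad\mbox{and}\quad\tr P\le\tau(p)+2\e.
\end{equation}
For this take $P=1_{[1/2,\infty)}(\Rea\varphi(p))$ and use $(*)$ together with the inequality $|t-1_{[1/2,\infty)}(t)|\le2|t^2-t|$.
\smallskip

1. Write $x=\Theta(a)$. A $*$-polynomial is $\|\cdot\|_2$-Lipschitz on norm bounded sets, uniformly in $k$. So $\varphi(x)\approx\Theta(\varphi(a))\approx\Theta(\psi(a))$, and one ball suffices.
\smallskip

2. Approximating $f$ by a polynomial within $\e$ on $[-2\|y\|,2\|y\|]$ and using $(*)$, we get $\varphi(x)\approx f(\Rea\varphi(y))$. For Hermitian matrices $H=\sum\lambda P_\lambda$ and $K=\sum\mu Q_\mu$ in spectral form,
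$$\|f(H)-f(K)\|_2^2=\sum_{\lambda,\mu}|f(\lambda)-f(\mu)|^2\tr(P_\lambda Q_\mu)\le\operatorname{Lip}(f)^2\|H-K\|_2^2.$$
Hence $\varphi(x)\approx f(\Rea\psi(y))$, and again one ball suffices.
\smallskip

3. Fix $\gamma>4\rk x$. Applying \eqref{eq:P} to $p=l(x)$, we get $\varphi(x)\approx P\varphi(x)$. The latter matrix has rank at most $m=\lfloor(\rk x+2\e)k\rfloor$. So it is a product of a $k\times m$ matrix of norm at most $1$ and an $m\times k$ matrix of norm at most $2\|x\|$. By $(**)$ for the operator norm, these products are covered by at most $(C/\e)^{4km}$ balls of radius $C\e$. For small $\e$ we have $4km\le\gamma k^2$.
\smallskip

4. Fix $\gamma>2\sum_i\tau(p_i)^2$ and choose projections $P_i$ for $\psi(p_i)$ as in \eqref{eq:P}. For small $\e$ the space $L=\sum_iP_i\IM_kP_i$ has real dimension at most $\gamma k^2$. Since $\varphi(p_i)\approx\psi(p_i)\approx P_i$, we have
$$\varphi(x)\approx\sum_iP_i\varphi(x)P_i.$$
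The right-hand side belongs to $L$ and has norm at most $2n\|x\|$. It remains to apply $(**)$ in $L$.
\smallskip

5. Keep $\gamma$, $P_i$ and $L$ from the preceding case and put $Z=\sum_iP_i$. Lemma~\ref{l:conj} gives a unitary $U$ with $\varphi(x)\approx U\psi(x)U^*$ and $\varphi(p_i)\approx U\psi(p_i)U^*$ for all $i$. Then $P_i\approx UP_iU^*$, whence $UP_i\approx P_iUP_i$. Consequently,
$$UZ\approx V:=\sum_iP_iUP_i\in L,\qquad\|V\|\le n.$$
Since $\psi(x)\approx Z\psi(x)Z$, we get $\varphi(x)\approx V\psi(x)V^*$. By $(**)$, the operator norm ball of radius $n$ in $L$ has an $\e$-net of at most $(C/\e)^{\gamma k^2}$ points. For some point $V_0$ of this net, $\varphi(x)\approx V_0\psi(x)V_0^*$.
\end{proof}

\section{Closedness properties of subalgebras of dimension zero}\label{s:zero}

For $S\subset M$ and $x\in M$ put
$$\Delta_S(x)=\inf\{\delta(x|a):a\subset S\mbox{ is finite}\},\qquad B_S=\{x\in M:\Delta_S(x)=0\}.$$

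\begin{theorem}\label{t:zero}
For each $S\subset M$ the set $B_S$ is a $\rho$-closed $*$-subalgebra containing $S$. Moreover,
\begin{enumerate}
\item $B_S$ is $W^*$-local;
\item if $A\subset B_S$ is a commutative von Neumann subalgebra without minimal projections, then $A'\cap M\subset B_S$;
\item $B_S\cap Q$ is weakly closed for each hyperfinite von Neumann subalgebra $Q\subset M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $B=B_S$ and $\Delta=\Delta_S$. By Lemma~\ref{l:chain}, for any finite sets $a,b\subset M$,
\begin{equation}\label{eq:trans0}
\delta(x|a)\le\delta(x|b)+\sum_{y\in b}\delta(y|a).
\end{equation}
Letting $a$ increase through the finite subsets of $S$, we obtain
\begin{equation}\label{eq:trans}
\Delta(x)\le\delta(x|b)+\sum_{y\in b}\Delta(y).
\end{equation}
In particular, $\Delta(x)\le\delta(x|b)$ for each finite $b\subset B$.

By \eqref{eq:trans} and Theorem~\ref{t:upper}(1), $B$ is a unital $*$-subalgebra containing $S$, and $\Delta$ is subadditive. Theorem~\ref{t:upper}(3) now gives
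$$|\Delta(x)-\Delta(y)|\le4\rho(x,y),$$
so $B$ is $\rho$-closed.

Let $y=y^*\in B$ and $t\in\mathbb R$. Choose Lipschitz functions $f_n$ equal to $0$ on $(-\infty,t]$ and to $1$ on $[t+\frac1n,\infty)$. By Theorem~\ref{t:upper}(2), $f_n(y)\in B$. Since
$$\rho\big(f_n(y),1_{(t,\infty)}(y)\big)\le\tau\big(1_{(t,t+1/n)}(y)\big)\to0,$$
the spectral projection $1_{(t,\infty)}(y)$ belongs to $B$.
\smallskip

1. Let $A$ be the weak closure of a commutative $*$-subalgebra of $B$. The set $\Proj(A)\cap B$ is a Boolean subalgebra of $\Proj(A)$. It is closed under countable suprema, as $B$ is $\rho$-closed, and it generates $A$ by the preceding paragraph. Therefore $\Proj(A)\subset B$.

Let $(q_j)$ be the at most countable family of minimal projections of $A$, and let $z=1-\sum_jq_j$. Take $x\in A$. The element $x(1-z)$ has the form $\sum_j\lambda_jq_j$. This series converges in rank, so $x(1-z)\in B$. For each $n$, split $z$ into $n$ projections $p_i\in A$ of equal trace. Theorem~\ref{t:upper}(4) gives $\Delta(xz)\le2/n$. Hence $xz\in B$ and $x\in B$.
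\smallskip

2. Split $1$ into $n$ projections $p_i\in A$ of equal trace. Each $x\in A'\cap M$ equals $\sum_ip_ixp_i$, so $\Delta(x)\le2/n$ for all $n$.
\smallskip

3. Let $N\subset Q$ be the weak closure of $D=B\cap Q$. We have to show that $N\subset B$. By (1), $D$ is $W^*$-local, so it is norm dense in $N$ by Theorem~\ref{t:dense}. By functional calculus, $\Proj(D)$ is norm dense in $\Proj(N)$. Commuting projections at distance less than $1$ coincide, so $D$ contains all central projections of $N$.

There is a central projection $z\in N$ such that $Nz$ has no minimal projections and $N(1-z)$ is a direct sum of at most countably many matrix algebras $Nz_j$. By density, $Nz_j=Dz_j\subset B$. Since $B$ is $\rho$-closed, $N(1-z)\subset B$.

Given $n$, split $z$ into projections $e_1,\dots,e_n\in N$ of equal trace. Approximate $\sum_{i=1}^nie_i$ in norm by a self-adjoint element $y\in Dz$. If the approximation is close enough, the projections $p_i=1_{(i-1/2,i+1/2)}(y)\in D$ have sum $z$ and traces at most $2/n$. By Theorem~\ref{t:upper}(5), each $x\in Nz$ satisfies $\Delta(x)\le2\sum_i\tau(p_i)^2\le4/n$. Since $n$ is arbitrary, $Nz\subset B$.
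\end{proof}

\section{Dense local subalgebras of the free group factor}\label{s:free}

In this section $M=L(\IF_\infty)$ with its canonical trace, and $w=\sum_{j\ge1}2^{-j}u_j$.

\begin{theorem}\label{t:lower}
For every $n\ge1$ we have
$$\delta(\{u_1,\dots,u_n\}|\emptyset)\ge n\quad\mbox{and}\quad\delta(w|\{u_1,\dots,u_{n-1}\})\ge1.$$
\end{theorem}

We need two standard facts on random matrices:
\begin{itemize}
\item if $U_1,\dots,U_m$ are independent Haar distributed $k\times k$ unitaries and $g$ is a non-trivial element of the free group on $m$ generators, then $\tr g(U_1,\dots,U_m)\to0$ in probability as $k\to\infty$ \cite{V91};
\item if $G$ is a random Hermitian $k\times k$ matrix with density proportional to $\exp(-k^2\|G\|_2^2/2)$, then $\|G\|\to2$ in probability \cite{AGZ}.
\end{itemize}
The next lemma is a form of Szarek's entropy estimate \cite{Sz}.

\begin{lemma}\label{l:ball}
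For all large enough $k$ and all $\e>0$, each closed $\|\cdot\|_2$-ball of radius $\e$ in the unitary group $\mathrm U(k)$ has Haar probability at most $2(17\e)^{k^2}$.
\end{lemma}

\begin{proof}
The Hermitian matrices with the norm $\|\cdot\|_2$ form a Euclidean space of dimension $d=k^2$. The density of $G$ is at most $(d/2\pi)^{d/2}$, and the unit ball has volume at most $(2\pi e/d)^{d/2}$. So $G$ falls into a given ball of radius $10\e$ with probability at most $(10\sqrt e\,\e)^d\le(17\e)^d$.

For large $k$ we have $\|G\|\le3$ with probability at least $\frac12$. Hence there are at least $\frac12(17\e)^{-d}$ Hermitian matrices of norm at most $3$ at mutual $\|\cdot\|_2$-distances greater than $10\e$. The Cayley transforms $U,U'$ of two such matrices $H,H'$ satisfy
$$2i(H-H')=(H+i)(U-U')(H'+i),$$
so $\|U-U'\|_2\ge\frac15\|H-H'\|_2>2\e$. The closed $\e$-balls around these unitaries are disjoint and have equal Haar measure.
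\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
Fix $\e>0$ and a test $T$. Let $F$ consist of $w,u_1,\dots,u_n$ and the elements occurring in $T$. By Kaplansky's Density Theorem, applied to the image of the full $C^*$-algebra $C^*(\IF_\infty)$ in $M$, each $x\in F$ can be approximated in $\|\cdot\|_2$ by an element $f_x$ of the group algebra whose norm in $C^*(\IF_\infty)$ is at most $2\|x\|$. We take $f_{u_j}=u_j$ for $j\le n$, and $f_w=\sum_{j\le s}2^{-j}u_j$ with a large $s\ge n$. The last choice is admissible because $\|w\|\ge\|w\|_2\ge\frac12$. We make the approximations so close that replacing each $x$ by $f_x$ changes each $\tau$-moment in $T$ by less than half of its tolerance.

Choose $m$ such that all $f_x$ involve only $u_1,\dots,u_m$. For $U=(U_1,\dots,U_m)\in\mathrm U(k)^m$ put $\varphi_U(x)=f_x(U)$ if $x\in F$, and $\varphi_U(x)=0$ otherwise. Then $\varphi_U$ is a model. By the first fact above, for large $k$ the set
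$$\Omega=\{U\in\mathrm U(k)^m:\varphi_U\in\Gamma_k(T)\}$$
has Haar probability at least $\frac12$.

If a set of models $\varphi_U$ is $(\{u_1,\dots,u_n\},\e)$-small, then each of the coordinates $U_1,\dots,U_n$ is confined to a ball of radius $\e$. By Lemma~\ref{l:ball},
$$N_k(\{u_1,\dots,u_n\}|\emptyset;\e,T)\ge2^{-n-1}(17\e)^{-nk^2}.$$
As $T$ is arbitrary, this proves the first inequality.

By Fubini's Theorem, we can fix all the coordinates except $U_n$ so that the corresponding section of $\Omega$ has probability at least $\frac12$. The models from this section agree on $u_1,\dots,u_{n-1}$, and any two of them satisfy
$$\|\varphi_U(w)-\varphi_{U'}(w)\|_2=2^{-n}\|U_n-U_n'\|_2.$$
Applying Lemma~\ref{l:ball} again, we obtain
$$N_k(w|\{u_1,\dots,u_{n-1}\};\e,T)\ge\tfrac14(17\cdot2^n\e)^{-k^2},$$
which proves the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
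Enlarging $S$, we can assume that it contains all the generators $u_n$. Put $B=B_S$. By Theorem~\ref{t:zero}, $B$ is a $W^*$-local subalgebra satisfying (3). It contains the group algebra, so it is weakly dense, and hence norm dense by Theorem~\ref{t:dense}.

To prove (2), let $A$ be a maximal commutative $*$-subalgebra of $B$. It is weakly closed. If $e$ were a minimal projection of $A$, then each self-adjoint element of $eBe$ would commute with $A$ and hence belong to $Ae=\IC e$. By density we would get $eMe=\IC e$, which is impossible in a $\mathrm{II}_1$ factor. So $A'\cap M\subset B$ by Theorem~\ref{t:zero}(2), and $A'\cap M=A$ by the maximality of $A$.

Put $X=C^*_r(\IF_\infty)$. The algebra $B\cap X$ is dense in $X$ and contains the norm closure of each of its commutative $*$-subalgebras. To finish the proof of (1) and (4), it remains to show that $B\cap X$ is meager in $X$. This set is covered by the countably many sets
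$$X_{a,m}=\{x\in X:h_\e(x|a)\le\tfrac15\log(1/\e)\mbox{ for all }\e\in(0,1/m)\},$$
where $a\subset S$ is finite and $m\ge1$.

We claim that $\delta(x|a)\le\frac15$ for each $x$ in the norm closure of $X_{a,m}$. Given $\e<1/m$, choose $y\in X_{a,m}$ with $\|x-y\|<\e$. By $(*)$, for a suitable test $T$ the values at $x$ of the models in a $(y,\e)$-small subset of $\Gamma_k(T)$ lie in a ball of radius $2\e$. By $(**)$, $h_\e(x|y)\le2\log9$. Lemma~\ref{l:chain} now gives
$$h_\e(x|a)\le\tfrac15\log(1/\e)+2\log9,$$
which proves the claim.

Suppose that the closure of $X_{a,m}$ has an interior point $x$. For some $t>0$ it also contains $x+tu_j$ for all $j$. By \eqref{eq:trans0} and Theorem~\ref{t:upper}(1), $\delta(u_j|a)\le\frac25$ for all $j$. Theorem~\ref{t:lower} and Lemma~\ref{l:chain} then imply
$$n\le\delta(a|\emptyset)+\sum_{j=1}^n\delta(u_j|a)\le2|a|+\tfrac25n$$
for every $n$, which is impossible. So each $X_{a,m}$ is nowhere dense and $B\cap X$ is meager. By Baire's Theorem, $X\not\subset B$.

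Finally, if $S=\{u_n\}_{n\ge1}$, then $\Delta_S(w)\ge1$ by Theorem~\ref{t:lower}, so $w\notin B$.
\end{proof}

Our method gives no counterexample in a hyperfinite algebra $M$: by Theorem~\ref{t:zero}(3), every weakly dense subalgebra of the form $B_S$ is then equal to $M$. By Corollary~\ref{c:char}, the remaining question from \cite{Thom} for the hyperfinite factor can be stated as follows.

\begin{problem}
Let $B$ be a weakly dense $W^*$-local subalgebra of the hyperfinite $\mathrm{II}_1$ factor $R$. Is $\Proj(B)$ dense in $\Proj(R)$ in the rank metric?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AGZ} G.W.~Anderson, A.~Guionnet, O.~Zeitouni, {\em An Introduction to Random Matrices}, Cambridge University Press, 2010.

\bibitem{BB} T.~Banakh, S.~Bardyla, {\em Characterizing chain-compact and chain-finite topological semilattices}, Semigroup Forum {\bf 98} (2019), 234--250; arXiv:1705.03238.

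\bibitem{BC} H.~Behncke, J.~Cuntz, {\em Local completeness of operator algebras}, Proc. Amer. Math. Soc. {\bf 62} (1977), 95--100.

\bibitem{BCh} D.P.~Blecher, I.~Choi, {\em A solution to Haagerup's problem: Normality of weights is commutatively determined}, arXiv:2610.35774.

\bibitem{Hayes} B.~Hayes, {\em 1-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018), 57--137.

\bibitem{J1} K.~Jung, {\em A free entropy dimension lemma}, Pacific J. Math. {\bf 211} (2003), 265--271.

\bibitem{J2} K.~Jung, {\em The free entropy dimension of hyperfinite von Neumann algebras}, Trans. Amer. Math. Soc. {\bf 355} (2003), 5053--5089.

\bibitem{J3} K.~Jung, {\em A hyperfinite inequality for free entropy dimension}, Proc. Amer. Math. Soc. {\bf 134} (2006), 2099--2108.

\bibitem{Kad} R.V.~Kadison, {\em Operator algebras with a faithful weakly-closed representation}, Ann. of Math. {\bf 64} (1956), 175--181.

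\bibitem{OK} A.V.~Osipov, K.~Kazachenko, {\em Idempotent ultrafilters and closed images of complete semilattices}, arXiv:2611.01545.

\bibitem{Ped} G.K.~Pedersen, {\em Operator algebras with weakly closed abelian subalgebras}, Bull. London Math. Soc. {\bf 4} (1972), 171--175.

\bibitem{Saito} K.~Sait\^o, {\em Non-commutative extension of Lusin's theorem}, T\^ohoku Math. J. {\bf 19} (1967), 332--340.

\bibitem{Sz} S.J.~Szarek, {\em Nets of Grassmann manifold and orthogonal group}, Proceedings of Research Workshop on Banach Space Theory (Iowa City, 1981), Univ. of Iowa, 1982, 169--185.

\bibitem{Thom} A.~Thom, {\em Subalgebras of von Neumann algebras}, MathOverflow question, August 2010; reproduced at \texttt{uq.stanford.edu/question/75}.

\bibitem{V91} D.~Voiculescu, {\em Limit laws for random matrices and free products}, Invent. Math. {\bf 104} (1991), 201--220.

\bibitem{V96} D.~Voiculescu, {\em The analogues of entropy and of Fisher's information measure in free probability theory III: The absence of Cartan subalgebras}, Geom. Funct. Anal. {\bf 6} (1996), 172--199.

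\end{thebibliography}

\end{document}
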